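# Well posedness for an elliptic system forces rectifiability and connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Among open sets with corkscrews and Ahlfors regular boundary, we identify those in which some second order elliptic system with constant coefficients, together with its adjoint, has a well posed $L^p$ Dirichlet problem. They are exactly the sets with uniformly rectifiable boundary that satisfy the weak local John condition. In particular, well posedness for the Lamé system, or for one equation with constant complex coefficients, implies well posedness for the Laplacian. The connectivity part of the argument applies to systems with bounded measurable coefficients. We use no maximum principle, no pointwise boundary estimate and no monotonicity formula.

## 1. Introduction

Barton [Bar17] showed how well posedness for an elliptic system in a Lipschitz domain passes from one range of exponents to another. Here we let the domain vary, and ask what well posedness says about its geometry. We consider systems

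$$Lu=-\operatorname{div}(\mathbf A\nabla u),\qquad u:\Omega\to\mathbb C^N,$$

whose coefficients are complex, bounded and measurable, and satisfy the Gårding inequality

$$\operatorname{Re}\int\mathbf A\nabla\varphi\cdot\overline{\nabla\varphi}\ge\mu\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R^d),$$

with $\mu>0$. We call such systems elliptic.

Throughout, $d=n+1\ge3$, $\Omega\subset\mathbb R^d$ is open, $E=\partial\Omega$, $\delta(X)=\operatorname{dist}(X,E)$, and $\sigma=\mathcal H^n|_E$. We assume that either $\Omega$ is bounded or $E$ is unbounded. We also assume that $E$ is Ahlfors regular: $\sigma(B(x,r))\approx r^n$ for $x\in E$ and $0<r<\operatorname{diam}E$. The *corkscrew condition* says that each such $B(x,r)\cap\Omega$ contains a ball of radius $cr$.

The *weak local John condition* says that there are $c,C>0$ with the following property. For each $X\in\Omega$ there is a set $F\subset E\cap B(X,C\delta(X))$ with $\sigma(F)\ge c\,\delta(X)^n$, such that every $y\in F$ is joined to $X$ by a path $\gamma$, parametrized by arc length from $y$, with $\delta(\gamma(s))\ge cs$.

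Let $\mathcal W$ be a Whitney decomposition of $\Omega$. To a cube $I\in\mathcal W$ of side $\ell_I$ we attach a dyadic cube $Q_I\subset E$ of length $\ell_I$ containing a point of $E$ nearest to $I$. For a nonnegative sequence $a=(a_I)$ put

$$\mathcal Na=\sup_Ia_I\mathbf 1_{Q_I},\qquad\mathcal Sa=\sum_Ia_I\mathbf 1_{Q_I}.$$

We measure solutions and data by

$$\langle u\rangle_I^2=\operatorname{avg}_{2I}\bigl(|u|^2+\ell_I^2|\nabla u|^2\bigr),\qquad[h,H]_I^2=\operatorname{avg}_I\bigl(\ell_I^2|h|^2+|H|^2\bigr).$$

For solutions, $\mathcal N\langle u\rangle$ is equivalent in $L^p(\sigma)$ to the usual averaged nontangential maximal function.

Let $Y$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla\cdot\|_2$. Its elements are extended by zero. For $f\in C_c^\infty(\mathbb R^d)$, let $\mathcal P_Lf\in f+Y$ solve $Lu=0$ in $\Omega$. Let $1<p<\infty$ and $q=p/(p-1)$. The Dirichlet problem for $L$ is well posed in $L^p$ if

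$$\|\mathcal N\langle\mathcal P_Lf\rangle\|_{L^p(\sigma)}\le C\|f\|_{L^p(\sigma)}\quad\text{for all such }f.\tag{$D_p$}$$

The Poisson regularity problem for $L^*$ is well posed in $L^q$ if, whenever $h,H\in L^2$ are compactly supported in $\Omega$, the solution $v\in Y$ of $L^*v=h-\operatorname{div}H$ satisfies

$$\|\mathcal N(\langle v\rangle/\ell)\|_{L^q(\sigma)}\le C\|\mathcal S[h,H]\|_{L^q(\sigma)}.\tag{$PR_q$}$$

Our main result is as follows.

**Theorem 1.1.** *Suppose that $\Omega$ satisfies the corkscrew condition. The following are equivalent.*

*(a) There are an elliptic system $L$ with constant coefficients and exponents $p,p_*\in(1,\infty)$ such that $(D_p)$ holds for $L$ and $(D_{p_*})$ holds for $L^*$.*

*(b) $E$ is uniformly rectifiable and $\Omega$ satisfies the weak local John condition.*

*(c) $(D_p)$ holds for the Laplacian for some $p\in(1,\infty)$.*

The equivalence of (b) and (c) is the theorem of Azzam, Hofmann, Martell, Mourgoglou and Tolsa [AHMMT20]. We prove that (a) implies (b). Two of the steps are of independent interest.

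**Theorem 1.2.** *Let $E$ be uniformly rectifiable and let $L$ be an elliptic system with bounded measurable coefficients. If $(D_p)$ holds for $L$ and $(PR_q)$ holds for $L^*$, then $\Omega$ satisfies the weak local John condition.*

**Theorem 1.3.** *If $L$ has constant coefficients and $(D_p)$ holds for $L$, then $(PR_q)$ holds for $L^*$.*

We next place these results among earlier work. For the Laplacian, well posedness in Lipschitz domains is due to Dahlberg [Dah77]. Necessity of uniform rectifiability was proved by Hofmann, Le, Martell and Nyström [HLMN17], following Lewis and Vogel [LV07]. Mourgoglou and Tolsa [MT20] gave another proof, based on [NTV14]. Necessity of the weak local John condition is the second part of [AHMMT20], and rests on the Alt–Caffarelli–Friedman formula.

Real equations with coefficients satisfying a Carleson condition were treated in uniform domains in [HMMTZ21]. The planar example of [DM21] shows that well posedness for arbitrary rough coefficients does not force rectifiability. For real equations, the analogue of Theorem 1.3 is due to Mourgoglou, Poggi and Tolsa [MPT22]; see also [BMP26].

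Those proofs use the positivity of the Green function. For systems there are many sufficient conditions for well posedness, for example [DKV88, HMT10], and relations among the Dirichlet and Poisson problems were studied in [MZ23]. We know of no published necessary condition of the form (b).

Our proofs use the bilateral corona decomposition of [HMM16], the half-space criterion and stopping time argument of [HLMN17], and the layers of bad cubes of [NTV14]. Positivity is replaced by an averaged decay estimate (Lemma 2.8), a Banach–Saks type averaging, and the Rellich identity.

Three questions are not settled here. We do not claim that (b) suffices for a given system. We do not know whether the hypothesis on $L^*$ can be dropped. We also do not treat operators of higher order.

### 1.1. Consequences of Theorem 1.1

The hypothesis on $L^*$ is automatic if $L^*=L$ or $L^*=\overline L$. This covers the Lamé system and every scalar elliptic equation with constant complex coefficients. Combining Theorem 1.1 with [AHMMT20] and [AHMNT17] gives the following.

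**Corollary 1.4.** *Suppose that $\Omega$ satisfies the corkscrew condition and that $(D_p)$ holds, for some $p$, for a constant coefficient elliptic system with $L^*=L$ or $L^*=\overline L$. Then harmonic measure is locally weak-$A_\infty$ with respect to $\sigma$, and $\Omega$ has interior big pieces of chord-arc domains. If $\Omega$ also satisfies the Harnack chain condition, it is a chord-arc domain.*

### 1.2. Outline of the paper

Section 2 collects basic estimates. Theorems 1.2 and 1.3 are proved in Sections 3 and 4. Section 5 reduces Theorem 1.1 to Lemma 5.4, which is proved in Section 6.

## 2. Preliminaries

Implicit constants depend only on $d$, $N$, ellipticity, and the constants and exponents in the hypotheses, unless we say otherwise.

Let $\mathbb D$ be the dyadic cubes of $E$ [DS93], with centers $x_Q$ and lengths $\ell(Q)$. Inclusion of dyadic cubes is understood in the dyadic tree. Each $Q$ contains $E\cap B(x_Q,c\ell(Q))$, and for some $\kappa>0$,

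$$\sigma\{x\in Q:\operatorname{dist}(x,E\setminus Q)\le\tau\ell(Q)\}\lesssim\tau^\kappa\sigma(Q).\tag{2.1}$$

We take Whitney cubes with $4\operatorname{diam}I\le\operatorname{dist}(4I,E)\le40\operatorname{diam}I$. Put $B_Q=B(x_Q,C_0\ell(Q))$ and $B_I=B_{Q_I}$, where $C_0\ge10$ is so large that $Q\subset\frac12B_Q$ and $4I\subset\frac12B_I$.

A family $\mathcal B\subset\mathbb D$ is *Carleson* if $\sum_{Q\in\mathcal B,\,Q\subset P}\sigma(Q)\le C\sigma(P)$ for all $P\in\mathbb D$. A family $\mathcal F\subset\mathcal W$ is Carleson if $\{Q_I:I\in\mathcal F\}$ is. Write $\|a\|_{\mathcal F}^p=\sum_{I\in\mathcal F}a_I^p\ell_I^n$. Hölder's inequality, the Carleson embedding theorem and its dual give, for Carleson $\mathcal F$,

$$\sum_Ia_Ib_I\ell_I^n\lesssim\|\mathcal Na\|_p\|\mathcal Sb\|_q,\qquad\|\mathcal S(a\mathbf 1_{\mathcal F})\|_p\lesssim\|a\|_{\mathcal F}\lesssim\|\mathcal Na\|_p.\tag{2.2}$$

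Let $\mathcal M$ be the Hardy–Littlewood maximal operator on $E$. Call $I$ and $J$ *neighbors* if $4I\cap4J\ne\emptyset$. By the maximal theorem, replacing $a_I$ by its maximum over the neighbors of $I$ changes $\|\mathcal Na\|_p$ and $\|\mathcal Sa\|_p$ by bounded factors.

We use three standard estimates. Let $B$ be a ball centered on $E$ of radius $r\lesssim\operatorname{diam}E$. Hardy's inequality [Lew88] and the trace inequality for measures of growth $r^n$ [Zie89] give

$$\sum_I\langle v\rangle_I^2\ell_I^{n-1}\lesssim\|\nabla v\|_2^2\qquad(v\in Y),\tag{2.3}$$

$$\operatorname{avg}_{E\cap B}|g-\operatorname{avg}_{2B}g|\lesssim r\operatorname{avg}_{2B}|\nabla g|.\tag{2.4}$$

Next, suppose that $v\in Y$ and $Lv=-\operatorname{div}H$ in $\Omega\cap2B$. The boundary Caccioppoli inequality and Gehring's lemma give an exponent $s>2$ such that

$$(\operatorname{avg}_B|\nabla v|^s)^{1/s}\lesssim\operatorname{avg}_{2B}|\nabla v|+\|H\|_\infty.\tag{2.5}$$

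We call $u$ a *vanishing solution* in $B$ if $Lu=0$ in $\Omega\cap B$ and $\zeta u\mathbf 1_\Omega\in Y$ for all $\zeta\in C_c^\infty(B)$. For such $u$, the Caccioppoli and Sobolev inequalities bound the $L^2$ mean of $u\mathbf 1_\Omega$ on $\frac14B$ by its $L^1$ mean on $\frac12B$.

**Lemma 2.6.** *Let $v\in Y$, $x\in E$, $r\lesssim\operatorname{diam}E$, and let $\xi$ be a constant matrix. If $\operatorname{avg}_{B(x,4r)}|\nabla v-\xi|\le\tau|\xi|$ with $\tau\le1$, then $|\xi(y-x)|\lesssim\tau^{1/d}|\xi|r$ for all $y\in E\cap B(x,r)$.*

*Proof.* Apply (2.4) to $v(y)-\xi y$. Since $v$ has zero trace, some function $\xi y-c$ has mean modulus $\lesssim\tau|\xi|r$ on $E\cap B(x,2r)$. This function is $|\xi|$-Lipschitz. By lower regularity its modulus is $\lesssim\tau^{1/d}|\xi|r$ on $E\cap B(x,r)$. ∎

The next lemma is the usual duality between $\mathcal N$ and $\mathcal S$; compare [HR13, MPT22].

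**Lemma 2.7.** *Assume $(PR_q)$ for $L^*$. If $u\in Y$ and $Lu=h-\operatorname{div}H$ with $\delta h,H\in L^2(\Omega)$, then $\|\mathcal N\langle u\rangle\|_p\lesssim\|\mathcal S(\ell[h,H])\|_p$.*

*Proof.* We may restrict the supremum defining $\mathcal N$ to finitely many cubes with $\langle u\rangle_I\ne0$. Its norm is then $\sum\langle u\rangle_Ic_I\ell_I^n$, where $c_I=\ell_I^{-n}\int_{E_I}g\,d\sigma$, the sets $E_I\subset Q_I$ are disjoint, $g\ge0$, and $\|g\|_q=1$. For $\psi\ge0$ we have $\int\psi\,\mathcal Sc\lesssim\int g\,\mathcal M\psi$, so $\|\mathcal Sc\|_q\lesssim1$. Put

$$(h',H')=\sum_I\frac{c_I\ell_I^n\mathbf 1_{2I}}{|2I|\,\langle u\rangle_I}\,(u,\ell_I^2\nabla u).$$

Then $\|\mathcal S[h',H']\|_q\lesssim1$. Let $v\in Y$ solve $L^*v=h'-\operatorname{div}H'$. The norm in question equals

$$\int u\cdot\overline{h'}+\nabla u\cdot\overline{H'}=\int h\cdot\bar v+H\cdot\overline{\nabla v}.$$

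Now apply (2.2) and $(PR_q)$. ∎

Solutions of systems need not be continuous at the boundary, but they do decay on average.

**Lemma 2.8.** *Let $\mathcal F\subset\mathcal W$ be a Carleson family of cubes of bounded size. Let $K\ge100$, with $K\ell_I\lesssim\operatorname{diam}E$ on $\mathcal F$. Suppose that for each $I\in\mathcal F$ there is a constant $c_I$, $|c_I|\le c_*$, such that $u-c_I$ is a vanishing solution in $KB_I$. Then*

$$\sum_{I\in\mathcal F}\min_{|c|\le c_*}\langle u-c\rangle_I\,\ell_I^n\lesssim K^{-1/2}\int_{\bigcup KB_I}\bigl(\mathcal M\mathcal N\langle u\rangle+c_*\bigr)\,d\sigma.$$

*Proof.* By Vitali's lemma, choose disjoint balls $B$ among the balls $\frac K{40}B_I$ so that each $I\in\mathcal F$ can be assigned to a chosen $B$ with $\frac K{40}B_I\subset5B$. Fix a chosen $B$, of radius $r$, and let $u-c$ be a vanishing solution in $40B$. Summing over the cubes assigned to $B$, (2.3) and the estimates for vanishing solutions give

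$$\sum\langle u-c\rangle_I^2\ell_I^{n-1}\lesssim r^{n-1}\Bigl(r^{-d}\int_{\Omega\cap20B}|u-c|\Bigr)^2\lesssim r^{n-1}\inf_{E\cap B}\bigl(\mathcal M\mathcal N\langle u\rangle+c_*\bigr)^2.$$

These cubes have $\ell_I\lesssim r/K$, so $\sum\ell_I^{n+1}\lesssim r^{n+1}/K$. Apply the Cauchy–Schwarz inequality and sum over $B$. ∎

## 3. Proof of Theorem 1.2

Fix $X_0\in\Omega$, rescale so that $\delta(X_0)=1$, and choose $x_0\in E$ with $|X_0-x_0|=1$. Put $B_0=B(x_0,10)$.

We will construct a solution that vanishes on the part of $E$ accessible from $X_0$ and on a small exceptional set. We show that it is small on a large family of accessible Whitney cubes. On the other hand, if the accessible part of $E$ were small, $(D_p)$ would make this solution close to a unit vector.

### 3.1. Cuts and pieces

Let $\zeta_I\in C_c^\infty(2I)$ be a Whitney partition of unity. For $\mathcal R\subset\mathcal W$ let $\chi_{\mathcal R}=\sum_{I\in\mathcal R}\zeta_I$. Let $\partial\mathcal R$ be the set of cubes $I$ having a neighbor $J$ such that exactly one of $I,J$ belongs to $\mathcal R$. If $I\notin\partial\mathcal R$, then $\chi_{\mathcal R}$ is identically $0$ or $1$ on $2I$.

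For $\mathcal D\subset\mathbb D$, let $\mathcal D^\partial$ be the set of $I\in\mathcal W$ having a neighbor $J$ such that some $Q\in\mathcal D$ contains exactly one of $Q_I,Q_J$. We claim that

$$\sum_{I\in\mathcal D^\partial}\ell_I^n\lesssim\sum_{Q\in\mathcal D}\sigma(Q),\quad\text{and $\mathcal D^\partial$ is Carleson if $\mathcal D$ is.}\tag{3.1}$$

Indeed, the contained cube $Q'$ satisfies $\ell(Q')\approx\ell(Q)$ or $\operatorname{dist}(Q',E\setminus Q)\lesssim\ell(Q')$. By (2.1), the measures of such cubes sum to $\lesssim\sigma(Q)$. Moreover, if $Q'\subset P\subset Q$, the same alternative holds with $P$ in place of $Q$. This localizes the estimate to any $P$.

We use the bilateral corona decomposition [HMM16, Section 2]. Given $\eta_0$ small and $K_0$ large, $\mathbb D$ is the disjoint union of bad cubes and of regimes $\mathbf S$, with the following properties.

* Each regime has a top cube containing all its members, and contains every cube between a member and the top.
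* The bad cubes and the tops form a Carleson family.
* Each regime has an $\eta_0$-Lipschitz graph $\Gamma_{\mathbf S}$ such that, for $Q\in\mathbf S$, points of $E$ in $B(x_Q,K_0\ell(Q))$ are within $\eta_0\ell(Q)$ of $\Gamma_{\mathbf S}$, and conversely.

Fix $\eta_0,K_0$ depending on $d$ and $C_0$. If $Q_I\in\mathbf S$, then $4I$ lies on one side of $\Gamma_{\mathbf S}$.

We partition $\mathcal W$ into *pieces*. The cubes $I$ with $Q_I\in\mathbf S$ on a given side of $\Gamma_{\mathbf S}$ form a piece $V$, and $Q(V)$ denotes the top of $\mathbf S$. If $Q_I$ is bad, then $V=\{I\}$ is a piece and $Q(V)=Q_I$. Let $V_I$ be the piece containing $I$.

Let $\rho(I)\in(0,\infty]$ be the infimum of all $A$ for which there is a path $\gamma$ from the center of $I$ to $X_0$, parametrized by arc length, with $\ell_I+s\le A\,\delta(\gamma(s))$. Write $D(I,J)=\ell_I+\ell_J+\operatorname{dist}(I,J)$.

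**Lemma 3.2.** *If $I,J$ are neighbors or lie in the same piece, then $\rho(J)\lesssim\rho(I)D(I,J)/\ell_I$.*

*Proof.* For neighbors, join the centers inside $4I\cup4J$ and continue along a path for $I$.

Now suppose that $I,J$ lie above $\Gamma_{\mathbf S}$, and put $D=D(I,J)$. From the center of $J$, travel up a distance $D$, then straight to the point at height $D$ above the center of $I$, then down. On the three legs the distance to $\Gamma_{\mathbf S}$ is $\gtrsim\ell_J+t$, $D$, and $\ell_I+t$ respectively, where $t$ is the height above the relevant center. At each of these scales $Q_I$ or $Q_J$ has an ancestor in $\mathbf S$ of comparable length. Hence the same lower bounds hold for $\delta$. Continue along a path for $I$. ∎

**Lemma 3.3.** *For every $A$ there is $\mathcal R_A\subset\mathcal W$ with $\{\rho\le A\}\subset\mathcal R_A\subset\{\rho\le CA\}$ such that $\partial\mathcal R_A$ is Carleson, uniformly in $A$. On $\partial\mathcal R_A$ we have $\rho\approx A$.*

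*Proof.* Let $J\in\mathcal R_A$ if $Q_J\subset Q_I$ for some $I\in V_J$ with $\rho(I)\le A$. The assertions about $\rho$ follow from Lemma 3.2.

Let $\mathcal D$ consist of the bad cubes, the tops, and, for each piece $V$, the maximal cubes of $\{Q_I:I\in V,\ \rho(I)\le A\}$. Each regime contributes at most two disjointed families, so $\mathcal D$ is Carleson uniformly in $A$.

Suppose that $I\notin\mathcal D^\partial$ and $Q_I$ is not bad, and let $J$ be a neighbor of $I$. Then $Q_I$ and $Q_J$ lie in the same cubes of $\mathcal D$, and so in the same regime. Since $4I$ meets $4J$, we have $V_I=V_J$. Thus both or neither of $I,J$ belong to $\mathcal R_A$, and $I\notin\partial\mathcal R_A$. Apply (3.1). ∎

**Lemma 3.4.** *For each small dyadic $\varepsilon$ there is a family $\mathcal F_0$ of Whitney cubes in $B(x_0,5)$ with $\ell_I\approx\varepsilon$, $\rho(I)\le C(\varepsilon)$ and $\sum_{\mathcal F_0}\ell_I^n\gtrsim1$.*

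*Proof.* Consider the closed dyadic cubes of side $\varepsilon$ in $B(x_0,5)$ whose distance to $E$ is at least $\varepsilon$. Let $U$ be the component of their union containing $X_0$. Then $U\supset B(X_0,1/2)$.

For $x\in E\cap B(x_0,1)$, the density of $U$ in $B(x,r)$ is zero when $r=\varepsilon$ and at least $6^{-d}$ when $r=3$. So it equals $6^{-d}$ for some $r_x\le3$. The relative isoperimetric inequality gives $\mathcal H^n(\partial U\cap B(x,r_x))\gtrsim r_x^n$. By Vitali's lemma and Ahlfors regularity, $\mathcal H^n(\partial U\cap B(x_0,4))\gtrsim1$.

On this part of $\partial U$ we have $\delta\approx\varepsilon$. Let $\mathcal F_0$ be the Whitney cubes that meet it. ∎

### 3.2. A sequence of cuts

We choose parameters in the following order, independently of $X_0$:

* a large integer $m$, and then a small $\eta>0$;
* a large $\lambda_0=\lambda_0(\eta)$, and then a large $K$ with $\lambda_0K^{-1/(2p)}\le\eta$;
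* $K_1=(C_1K)^{m+1}$ with $C_1$ a large constant, and $\varepsilon\ll1/K_1$.

Let $A_0=C(\varepsilon)$ be as in Lemma 3.4. Put $A_j=K_1^{2j}A_0$ and $\mathcal C_j=\partial\mathcal R_{A_j}$. The families $\mathcal C_j$ are pairwise disjoint.

The family $\mathcal T=\{I:I\cap B_0\ne\emptyset,\ \ell(Q(V_I))\le K_1\ell_I\}$ satisfies $\sum_{\mathcal T}\ell_I^n\le C(K_1)$. Hence there is $j_0$, bounded in terms of the parameters, such that

$$\lambda_0\|1\|_{\mathcal C_j\cap\mathcal T}\le\eta\qquad\text{for }j_0<j\le j_0+m.\tag{3.5}$$

For $1\le k\le m$ define

$$\mathcal F_k=\{J\in\mathcal C_{j_0+k}\setminus\mathcal T:\ J\text{ meets }KB_I\text{ for some }I\in\mathcal F_{k-1}\}.$$

All the $\mathcal F_k$ are Carleson, with constants independent of the parameters. The balls $KB_I$ for $I\in\mathcal F_k$, and the Whitney cubes meeting them, lie in $B(x_0,8)$.

Let $\mathcal V$ be the set of pieces having a cube that meets $B_0$. Let $Z$ be the set of points of $E\cap B_0$ lying in $B_{Q(V)}$ for at least $m$ pieces $V\in\mathcal V$. Only boundedly many $V\in\mathcal V$ have $\ell(Q(V))\ge16$, since each such regime contains a cube of length $16$ near $B_0$. The packing of the corona decomposition therefore gives $\sigma(Z)\lesssim1/m$.

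**Lemma 3.6.** *If $I\in\mathcal F_m$, then $E\cap\overline{KB_I}\subset Z$.*

*Proof.* There is a chain $I_1,\dots,I_m=I$ with $I_k\in\mathcal F_k$ and $I_{k+1}\cap KB_{I_k}\ne\emptyset$. For $k<k'$ we have $D(I_k,I_{k'})\le K_1\ell_{I_k}$, whereas $\rho(I_{k'})\gtrsim K_1^2\rho(I_k)$. By Lemma 3.2 the $m$ pieces $V_{I_k}$ are distinct.

Since $I_k\notin\mathcal T$, the ball $\overline{KB_I}$ lies within distance $K_1\ell_{I_k}<\ell(Q(V_{I_k}))$ of $Q_{I_k}$. It is thus contained in $B_{Q(V_{I_k})}$ for every $k$. ∎

Let $A=CA_{j_0+m}$ with $C$ large. Let $F$ be the set of points of $E\cap\overline{B_0}$ that are limits of centers of cubes with $\rho\le A$. By the Arzelà–Ascoli theorem, each point of $F$ is joined to $X_0$ by a path with $\delta(\gamma(s))\ge s/A$. So it suffices to prove that $\sigma(F)\gtrsim1$.

### 3.3. The iteration

The set $F'=F\cup\bigcup_{I\in\mathcal F_m}(E\cap\overline{KB_I})$ is compact, because these balls can accumulate only on $F$. By Lemma 3.6, $\sigma(F')\le\sigma(F)+C/m$.

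Choose $f\in C_c^\infty(\mathbb R^d)$ with $f=1$ near $F'$ and $\|f\|_{L^p(\sigma)}\le\sigma(F')^{1/p}+\eta$. Fix a unit vector $e\in\mathbb C^N$ and set

$$w=e-\mathcal P_L(fe).$$

We first remove the region where $w$ is large. Let $a_J$ be the maximum of $\langle w\rangle_I$ over the neighbors $I$ of $J$ that meet $B_0$, and zero if there are none. By $(D_p)$, $\|\mathcal Na\|_p\lesssim1$, so $\sum_k2^{kp}\sigma\{\mathcal Na>2^k\}\lesssim1$. If $\lambda_0(\eta)$ is large enough, there is therefore $\lambda\in[1,\lambda_0]$ with

$$\lambda^p\sigma\{\mathcal Na>\lambda\}\le\eta^p.$$

Let $\mathcal D_\lambda$ be the maximal cubes among the $Q_J$ with $a_J>\lambda$. Let $\mathcal G$ be the set of $I$ for which $Q_I$ lies in no cube of $\mathcal D_\lambda$. Put $\alpha_I=\langle w\rangle_I$ if $I\in\mathcal G\cup\partial\mathcal G$ and $I$ meets $B_0$, and $\alpha_I=0$ otherwise. Then $\alpha\le\lambda$. Since $\partial\mathcal G\subset\mathcal D_\lambda^\partial$, (3.1) shows that $\partial\mathcal G$ is Carleson and

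$$\|\alpha\|_{\partial\mathcal G}\lesssim\eta.\tag{3.7}$$

We claim that, with constants independent of the parameters,

$$\|\alpha\|_{\mathcal F_m}\lesssim\eta,\qquad\|\alpha\|_{\mathcal F_{k-1}}\lesssim\|\alpha\|_{\mathcal F_k}+\eta\quad(1\le k\le m).\tag{3.8}$$

For $I\in\mathcal F_m$, the function $w$ is a vanishing solution in $KB_I$. Lemma 2.8 gives $\|\alpha\|_{\mathcal F_m}^p\lesssim\lambda^{p-1}K^{-1/2}\le\eta^p$. This is the first inequality.

For the second, let $j=j_0+k$. Choose $\psi\in C_c^\infty(B_0)$ with $\psi=1$ on $B(x_0,9)$, and put

$$\chi=\psi\,\chi_{\mathcal G}\,\chi_{\mathcal R_{A_j}},\qquad u=\chi w.$$

The support of $\chi$ meets $E$ only in $F$, and $w\in(1-f)e+Y$. By Hardy's inequality, $u\in Y$ and $Lu=h-\operatorname{div}H$, where

$$H=\mathbf A(w\otimes\nabla\chi),\qquad h=-\mathbf A\nabla w\cdot\nabla\chi,\qquad H,\ \delta h\in L^2.$$

Moreover,

$$\ell_I[h,H]_I\lesssim\alpha_I\bigl(\mathbf 1_{\mathcal C_j}(I)+\mathbf 1_{\partial\mathcal G}(I)+\ell_I\bigr).$$

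Write $u=u'+u''$, where $u'\in Y$ is the solution with data $(h,H)$ restricted to the cubes of $\mathcal F_k\cup(\mathcal C_j\cap\mathcal T)\cup\partial\mathcal G$. Lemma 2.7, (2.2), (3.5) and (3.7) give

$$\|\mathcal N\langle u'\rangle\|_p\lesssim\|\alpha\|_{\mathcal F_k}+\eta,\qquad\|\mathcal N\langle u''\rangle\|_p\lesssim\lambda.$$

By the definition of $\mathcal F_k$, the function $u''$ is a vanishing solution in $KB_I$ for every $I\in\mathcal F_{k-1}$. Lemma 2.8 yields

$$\|\min(\lambda,\langle u''\rangle)\|_{\mathcal F_{k-1}}^p\lesssim\lambda^pK^{-1/2}\le\eta^p.$$

Let $I\in\mathcal F_{k-1}\setminus\partial\mathcal G$ with $\alpha_I\ne0$. All neighbors of $I$ have $\rho\le A_j$, so $\chi=1$ on $2I$. Hence $\alpha_I\le\langle u'\rangle_I+\min(\lambda,\langle u''\rangle_I)$. Together with (2.2) and (3.7), this proves (3.8).

Iterating gives $\|\alpha\|_{\mathcal F_0}\le C^{m+1}\eta$. For $I\in\mathcal F_0\cap\mathcal G$ we have $1\le\alpha_I+\langle\mathcal P_L(fe)\rangle_I$. The remaining cubes of $\mathcal F_0$ satisfy $\sum\ell_I^n\lesssim\eta^p$. By Lemma 3.4 and $(D_p)$,

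$$1\lesssim\|1\|_{\mathcal F_0}\lesssim C^{m+1}\eta+\bigl(\sigma(F)+1/m\bigr)^{1/p}.$$

Taking $m$ large and then $\eta$ small gives $\sigma(F)\gtrsim1$. This proves Theorem 1.2. ∎

## 4. Proof of Theorem 1.3

From now on $L$ has constant coefficients. For $v\in Y$ and $x\in E$ put

$$v^\sharp(x)=\sup_{r>0}\operatorname{avg}_{B(x,r)}|\nabla v|.$$

For a measure $\nu$ put $\nu^*(x)=\sup_{r>0}r^{-n}|\nu|(B(x,r))$.

The idea of the next lemma is that if $\nabla v$ is much larger than the conormal derivative of $v$, then $E$ is flat, and singular integrals can be estimated on a graph.

**Lemma 4.1.** *Assume $(D_p)$ for $L$. Let $h$ be bounded and compactly supported in $\Omega$, put $c_I=\ell_I\|h\|_{L^\infty(I)}$, and let $v\in Y$ solve $L^*v=h$. Then in $\mathbb R^d$ we have $L^*v=\nu:=h\,dX-k\,\sigma$, where*

$$\int_Ef\cdot\bar k\,d\sigma=\int_\Omega\mathcal P_Lf\cdot\bar h\qquad(f\in C_c^\infty(\mathbb R^d)),\tag{4.2}$$

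*and $\|k\|_q+\|\nu^*\|_q+\|v^\sharp\|_q\lesssim\|\mathcal Sc\|_q$.*

*Proof.* Normalize $\|\mathcal Sc\|_q=1$. By (2.2) and $(D_p)$, formula (4.2) defines $k$ with $\|k\|_q\lesssim1$. Since $\int\mathbf A\nabla f\cdot\overline{\nabla v}=\int(f-\mathcal P_Lf)\cdot\bar h$, we have $L^*v=\nu$.

For $x\in E$ we have $|\nu|(B(x,r))\lesssim\int_{B(x,Cr)}(|k|+\mathcal Sc)\,d\sigma$. Thus $\|\nu^*\|_q\lesssim1$ and $|\nu|(B(x,r))\lesssim r^{n/p}$.

Let $\Phi$ be the gradient of the fundamental matrix of $L^*$. It is odd, smooth away from $0$, and homogeneous of degree $-n$. Then $\nabla v=\Phi*\nu$, because the difference is an entire solution whose means on large balls tend to zero.

Put $\xi(z,r)=\int_{|z-y|>r}\Phi(z-y)\,d\nu(y)$ and $\xi_Q=\xi(x_Q,\ell(Q))$. Splitting $\nu$ into near and far parts gives

$$\operatorname{avg}_{B(x,r)}|\nabla v-\xi(x,r)|+|\xi(x,r)-\xi(z,r')|\lesssim\nu^*(x)\quad\text{if }|x-z|\lesssim r\approx r'.\tag{4.3}$$

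Fix $P\in\mathbb D$ and let $\xi^*=\sup_{Q\subset P}|\xi_Q|\mathbf 1_Q$. We claim that for $\lambda>|\xi_P|$ and small $\gamma$,

$$\sigma\{\xi^*>3\lambda,\ \nu^*\le\gamma\lambda\}\lesssim\gamma\,\sigma\{\xi^*>\lambda\}.\tag{4.4}$$

Let $Q\subset P$ be maximal with $|\xi_Q|>\lambda$. Let $D$ be the part of the left-hand set in $Q$, and suppose that $D\ne\emptyset$. Then $|\xi_Q|\le(1+C\gamma)\lambda$.

Fix a small $\tau$, and let $\gamma\ll\tau$. For $x\in D$, let $r_x$ be the length of the largest cube $Q'$ with $x\in Q'\subset Q$ and $|\xi_{Q'}-\xi_Q|>\tau\lambda$. By (4.3),

$$\operatorname{avg}_{B(x,4r)}|\nabla v-\xi_Q|\le2\tau|\xi_Q|\qquad\text{for }r_x\le r\lesssim\ell(Q).$$

Choose disjoint balls $B(x_i,r_i)$ among the $B(x,r_x)$ whose fivefold dilates cover $D$. Lemma 2.6 gives

$$|\xi_Q(x_i-x_j)|\lesssim\tau^{1/d}|\xi_Q|\,|x_i-x_j|.$$

Consider the largest of the real and imaginary parts of the rows of $\xi_Q$. If $\tau$ is small, the points $x_i$ lie on a $1$-Lipschitz graph $\Sigma$ over the hyperplane orthogonal to this vector. By (4.3), for $z\in\Sigma\cap B(x_i,r_i)$,

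$$|\xi(z,r_i)-\xi(z,\ell(Q))|\ge\tau\lambda/2.$$

The singular integral with kernel $\Phi$ is bounded on $L^2(\Sigma)$ [DS91]. Hence its maximal truncation maps finite measures on $\mathbb R^d$ into $L^{1,\infty}(\Sigma)$ [Tol14, Chapter 2]. Therefore

$$\sigma(D)\lesssim\sum r_i^n\lesssim|\nu|(2B_Q)/\lambda\lesssim\gamma\,\sigma(Q),$$

which proves (4.4).

Integrating (4.4) gives $\|\xi^*\|_q\lesssim|\xi_P|\sigma(P)^{1/q}+\|\nu^*\|_q\lesssim1$. Any bounded part of $E$ is covered by boundedly many cubes $P$ of each sufficiently coarse generation. So (4.3) gives $\|v^\sharp\|_q\lesssim1$. ∎

*Proof of Theorem 1.3.* For $h$ as in Lemma 4.1, interior estimates and (2.4) give

$$\langle v\rangle_I/\ell_I\lesssim\inf_{Q_I}v^\sharp+\ell_I\|h\|_{L^\infty(3I)}.$$

Hence $\|\mathcal N(\langle v\rangle/\ell)\|_q\lesssim\|\mathcal Sc\|_q$.

For general $(h,H)$, let $v_I$ be the potential in $\mathbb R^d$ of $h\mathbf 1_I-\operatorname{div}(H\mathbf 1_I)$, multiplied by a cutoff supported in $2I$ and equal to $1$ on $\frac32I$. Then $\langle v_I\rangle_I\lesssim\ell_I[h,H]_I$. Also $L^*v_I$ differs from $h\mathbf 1_I-\operatorname{div}(H\mathbf 1_I)$ by a function supported in $2I$ and bounded by $C[h,H]_I/\ell_I$. Apply the previous case to $v-\sum v_I$. ∎

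## 5. Proof of Theorem 1.1

Assume (a). By Theorems 1.2 and 1.3, it remains to show that $E$ is uniformly rectifiable.

Call $Q\in\mathbb D$ *$\varepsilon$-good* if there is a half-space $U$ such that, with $B=B(x_Q,\varepsilon^{-2}\ell(Q))$,

1. every point of $\partial U\cap B$ is within $\varepsilon\ell(Q)$ of $E$;
2. $\operatorname{dist}(Q,\partial U)\le3C_0\ell(Q)$;
3. $U\cap B\cap E=\emptyset$.

Otherwise call $Q$ *$\varepsilon$-bad*. By the weak half-space approximation criterion of [HLMN17], $E$ is uniformly rectifiable if the $\varepsilon$-bad cubes are Carleson for every small $\varepsilon$. Fix $\varepsilon$.

We use the following form of the John–Nirenberg lemma.

**Lemma 5.1.** *Let $\mathcal B\subset\mathbb D$. Suppose that for each $P\in\mathcal B$, the points of $P$ lying in at most $M$ cubes of $\mathcal B$ contained in $P$ have measure at least $\eta\sigma(P)$. Then $\mathcal B$ is Carleson with constant $M/\eta$.*

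*Proof.* The $M$th generation of $\mathcal B$ below $P$ has measure at most $(1-\eta)\sigma(P)$. Sum the geometric series. ∎

For small $\tau>0$, let $\varphi_Q$ be the product of

$$\min\Bigl(1,\ \frac{(\operatorname{dist}(X,E\setminus Q)-\operatorname{dist}(X,Q))_+}{\tau\ell(Q)}\Bigr)$$

with a cutoff supported in $2B_Q$ and equal to $1$ on $B_Q$. Then $|\nabla\varphi_Q|\lesssim1/(\tau\ell(Q))$, and $\varphi_Q\varphi_{Q'}=0$ if $Q\cap Q'=\emptyset$. Also $\varphi_Q=1$ on $B(x,\tau\ell(Q))$ whenever $x\in Q$ and $\operatorname{dist}(x,E\setminus Q)\ge3\tau\ell(Q)$.

**Lemma 5.2.** *For each $P\in\mathbb D$ there are $G\in Y$ and $F\subset P$ with $\sigma(F)\gtrsim\sigma(P)$ such that $LG=0$ in $\Omega\cap\{\delta<c\ell(P)\}$, $G^\sharp\lesssim1$ on $F$, and*

$$\inf_\xi\operatorname{avg}_{2B_Q}|\nabla G-\xi|\gtrsim1\quad\text{whenever }Q\cap F\ne\emptyset\text{ and }\ell(Q)\le c\ell(P).$$

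*Proof.* Let $\ell(P)=1$. Take $B=B(x_P,c)$ with $E\cap3B\subset P$, and a cutoff $\phi\in C_c^\infty(3B)$ equal to $1$ on $2B$. For a unit vector $e$, the function $y=\mathcal P_{L^*}(\phi e)-\phi e\in Y$ has bounded energy.

By the corkscrew condition, $B$ contains $\gtrsim t^{-n}$ Whitney cubes of side $\approx t$. By (2.3), one of them satisfies $\langle y\rangle_I^2\lesssim t$. Fix $t$ small, and let $G\in Y$ solve $LG=e\mathbf 1_I/|I|$.

Apply Lemma 4.1 with $L$ and $L^*$ interchanged, and let $q_*$ be the exponent conjugate to $p_*$. We obtain $\|k\|_{q_*}+\|G^\sharp\|_{q_*}\lesssim1$ and $|\int\phi e\cdot\bar k\,d\sigma|\ge1/2$. Since $\phi$ is Lipschitz, there are a cube $P'\subset P$ with $\ell(P')\approx1$ and a unit vector $e'$ such that

$$\operatorname{avg}_{P'}\operatorname{Re}(k\cdot\overline{e'})\ge c'\gtrsim1.$$

Remove the maximal subcubes of $P'$ on which this average is less than $c'/2$. The integral of $|k|$ over the remainder is $\gtrsim1$, so the remainder has measure $\gtrsim1$ by Hölder's inequality. Remove also the points where $G^\sharp+\mathcal M(|k|^{q_*})$ exceeds a large constant. Call the resulting set $F$.

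If a small cube $Q$ meets $F$, then $|\int_Qk|\gtrsim\sigma(Q)$ and $\int_Q|k|^{q_*}\lesssim\sigma(Q)$. By (2.1), for a fixed small $\tau$ and every $\xi$,

$$\sigma(Q)\lesssim\Bigl|\int\varphi_Qk\,d\sigma\Bigr|=\Bigl|\int\mathbf A(\nabla G-\xi)\cdot\nabla\varphi_Q\Bigr|.$$

This gives the lower bound. ∎

**Lemma 5.3.** *There is $\Lambda=\Lambda(\varepsilon)$ with the following property. Let $G,F$ be as in Lemma 5.2, and let $Q$ be an $\varepsilon$-bad cube meeting $F$ with $\ell(Q)\le\Lambda^{-2}\ell(P)$. Then there is $X_Q\in\Omega\cap\Lambda B_Q$ with $\delta(X_Q)\ge\ell(Q)/\Lambda$ and $\ell(Q)|\nabla^2G(X_Q)|\ge1/\Lambda$.*

*Proof.* Otherwise take counterexamples with $\Lambda\to\infty$. Rescale so that $x_Q=0$ and $\ell(Q)=1$, preserving gradients. Along a subsequence the boundaries converge locally to an Ahlfors regular set $E_\infty$.

By (2.4) and (2.5), the functions converge weakly in $W^{1,2}_{\rm loc}$ to some $G_\infty$. The convergence is smooth off $E_\infty$, so the gradients converge in $L^1_{\rm loc}$. Thus $G_\infty$ is affine on each component of $\mathbb R^d\setminus E_\infty$, but is not affine on $2B_Q$. Let $U$ be a component meeting $2B_Q$ on which $G_\infty$ equals a nonconstant affine function $g$.

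We claim that $g=0$ on $\partial U$. Suppose that $g(y)\ne0$ for some $y\in\partial U$, and let $\delta_\infty=\operatorname{dist}(\cdot,E_\infty)$. Hardy's inequality and Fatou's lemma give $\int_{U\cap B}\delta_\infty^{-2}<\infty$ for a small ball $B$ about $y$. The functions $\mathbf 1_U\min(1,\delta_\infty/t)$ vanish on $E_\infty$, and their gradients tend to zero in $L^2(B)$ as $t\to0$. Then (2.4) gives $|U\cap B|=0$, which is absurd.

So $\partial U$ lies in a hyperplane $\Pi$. The set $U$ cannot contain both sides of $\Pi$, since $G_\infty$ is not affine. Hence $U$ is a half-space and $\Pi\subset E_\infty$. Since $0\notin U$, the plane $\Pi$ meets $2B_Q$. Moving $\Pi$ into $U$ by $\varepsilon/2$ shows that $Q$ is eventually $\varepsilon$-good, a contradiction. ∎

The following is the main step. Note that $G$ solves an equation for $L$, while the proof uses solutions for $L^*$.

**Lemma 5.4.** *Assume $(D_p)$ for $L$. Let $G\in Y$, let $\Lambda$ be large, and let $\mathcal B$ be a family of $\varepsilon$-bad cubes. Suppose that for each $Q\in\mathcal B$:*

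* *$\Lambda\ell(Q)\le\operatorname{diam}E$ and $LG=0$ in $\Omega\cap2\Lambda B_Q$;*
* *$G^\sharp\le\Lambda$ at some point of $Q$;*
* *there is a point $X_Q$ as in Lemma 5.3.*

*Then $\mathcal B$ is Carleson, with a constant depending only on $\varepsilon$, $\Lambda$ and the standing constants.*

*Proof of Theorem 1.1.* Given $P$, apply Lemma 5.4 to the cubes of Lemma 5.3. By Chebyshev's inequality, half of the points of $F$ lie in at most $C(\varepsilon)$ $\varepsilon$-bad subcubes of $P$. By Lemma 5.1 the $\varepsilon$-bad cubes are Carleson. Thus $E$ is uniformly rectifiable, and (a) implies (b). By [AHMMT20], (b) implies (c). Finally, (c) is a case of (a). ∎

## 6. Proof of Lemma 5.4

Constants may now depend on $\varepsilon$ and $\Lambda$. We use a large integer $T$, a small $\theta>0$, and large integers $J,M,K$, chosen in that order. Implicit constants do not depend on these five parameters.

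Suppose that the Carleson constant of $\mathcal B$ is sufficiently large in terms of them. We will construct a solution with small conormal derivative whose gradient is not small. This forces a large part of $E$ to lie near Lipschitz graphs, which cannot carry many layers of bad cubes.

### 6.1. Layers and sources

As in [NTV14], there are $P\in\mathcal B$ and finite disjointed families $\mathcal L_0=\{P\},\mathcal L_1,\dots,\mathcal L_M\subset\mathcal B$ with the following properties.

* For $j\ge1$, each $Q\in\mathcal L_j$ lies in a cube $\widehat Q\in\mathcal L_{j-1}$ with
$$E\cap KB_Q\subset\widehat Q,\qquad K\ell(Q)\le\ell(\widehat Q).\tag{6.1}$$
* Every cube of every layer contains a cube of $\mathcal L_M$.
* The union $P_*$ of $\mathcal L_M$ satisfies $\sigma(P\setminus P_*)\le\sigma(P)/K$.

To see this, fix a large $g$. By Lemma 5.1 there is $P$ whose $gM$th generation in $\mathcal B$ covers all but $\sigma(P)/(2K)$ of it. Take the generations $jg$ as layers, and delete the cubes violating (6.1) together with their descendants. By (2.1) the loss is $\lesssim M(K2^{-g})^\kappa\sigma(P)$. Finally keep finitely many cubes of the last layer, and their ancestors.

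Rescale so that $\ell(P)=1$. Take $B=B(x_P,c)$ with $E\cap3B\subset P$, and $\phi\in C_c^\infty(B)$ with $0\le\phi\le1$ and $\phi=1$ on $\frac12B$.

For each $Q$ in the layers, interior estimates near $X_Q$ provide an index $i(Q)$ and a smooth field $H_Q$, supported in $B(X_Q,\delta(X_Q)/2)$, such that

$$|H_Q|+\ell(Q)|\nabla H_Q|\lesssim1,\qquad\int\nabla\partial_{i(Q)}G\cdot\overline{H_Q}=\sigma(Q).$$

Also $|\nabla G|\lesssim1$ on the support of $H_Q$.

Starting with $dM$ layers and retaining $M$ of them, we may assume that one index $i$ satisfies

$$\sum_{Q\in\mathcal L_j,\ i(Q)=i}\phi(x_Q)\sigma(Q)\gtrsim1\qquad(1\le j\le M).\tag{6.2}$$

Let $H_j$ be the sum of the $H_Q$ over the cubes in (6.2), and let $h_j=-\operatorname{div}H_j$. Let $v_j,k_j$ be the functions associated with $h_j$ in Lemma 4.1. The supports of the $H_Q$ in one layer have bounded overlap, and the Whitney cubes meeting them form a Carleson family. Thus $\|\mathcal Sc\|_q\lesssim1$ in Lemma 4.1, and

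$$|H_j|\lesssim1,\qquad\|k_j\|_q\lesssim1,\qquad\|\nabla v_j\|_2\lesssim\|H_j\|_2\lesssim K^{-1/2}.\tag{6.3}$$

### 6.2. Averaging the conormal derivatives

Let $\mathbb E_j$ act on functions on $P$ by averaging over each cube of $\mathcal L_j$, and as the identity elsewhere. These are conditional expectations for an increasing filtration. We claim that

$$\|\mathbb E_{j'}k_j\|_{L^1(P)}\lesssim K^{-1/2}\qquad(j'<j).\tag{6.4}$$

Let $f_0=\mathbb E_{j'}f_0$ with $|f_0|\le1$, extended by zero outside $P$. By (6.1), $f_0$ is constant on $E\cap KB_Q$ for each $Q\in\mathcal L_j$. We may approximate it in $L^p(\sigma)$ by functions $f\in C_c^\infty(\mathbb R^d)$, $|f|\le1$, that are constant near each of the finitely many compact sets $E\cap\overline{\frac K2B_Q}$.

By (4.2), $\int f\cdot\overline{k_j}\,d\sigma=\int\nabla\mathcal P_Lf\cdot\overline{H_j}$. Apply Lemma 2.8 to the Whitney cubes meeting the support of $H_j$, with $cK$ in place of $K$ and $c_*=1$. By $(D_p)$, the integral is $O(K^{-1/2})$. This proves (6.4).

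Color a triple $1\le j<j'<j''\le M$ red if $\|(\mathbb E_{j''}-\mathbb E_{j'})k_j\|_q>\theta$, and blue otherwise. For martingale differences $D_s$, Burkholder's inequalities give

$$\Bigl(\sum\|D_s\|_q^{\max(q,2)}\Bigr)^{1/\max(q,2)}\lesssim\Bigl\|\sum D_s\Bigr\|_q\lesssim\Bigl(\sum\|D_s\|_q^{\min(q,2)}\Bigr)^{1/\min(q,2)}.$$

By the first inequality, a set all of whose triples are red has at most $C(\theta)$ elements. By Ramsey's theorem, if $M$ is large there are $j_0<\dots<j_{2J+T}$ all of whose triples are blue.

Put $a=j_{2J}$ and $b=j_{2J+T}$. Let $v,h,k$ be the averages of $v_j,h_j,k_j$ over $j=j_1,j_3,\dots,j_{2J-1}$, and let $\nu=h\,dX-k\sigma$.

The function $\mathbb E_bk_{j_{2s-1}}$ differs from the martingale difference $(\mathbb E_{j_{2s}}-\mathbb E_{j_{2s-2}})k_{j_{2s-1}}$ by $O(\theta+K^{-1/2})$ in $L^1$. For $J$ and $K$ large, the second Burkholder inequality therefore gives

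$$\|\mathbb E_bk\|_{L^1(P)}\lesssim\theta.\tag{6.5}$$

By Lemma 4.1, the function $W=1+v^\sharp+\nu^*$ satisfies $\|W\|_{L^q(P)}\lesssim1$.

Call $Q\in\mathbb D$ a *window cube* if it contains a cube of $\mathcal L_{b-1}$ and is contained in a cube of $\mathcal L_a$.

### 6.3. The Rellich flux

Define a vector field $\Theta\in L^1(\mathbb R^d)$ by

$$\Theta_l=(\mathbf A\nabla G)_l\cdot\overline{\partial_iv}+\partial_iG\cdot\overline{(\mathbf A^*\nabla v)_l}-\delta_{li}\,\mathbf A\nabla G\cdot\overline{\nabla v}.$$

Because $\mathbf A$ is constant, $\operatorname{div}\Theta=-\partial_iG\cdot\bar h$ in $B\setminus E$. For Lipschitz $\varphi$ supported in $B$, put

$$\beta(\varphi)=\int\varphi\,\partial_iG\cdot\bar h-\int\Theta\cdot\nabla\varphi.$$

The distribution $\beta$ is supported on $E$.

For $\varphi=\phi$, the first integral is the average of the sums in (6.2), up to $O(1/K)$. The second is $O(K^{-1/2})$ by (2.5) and (6.3). Hence

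$$|\beta(\phi)|\gtrsim1.\tag{6.6}$$

Let $r(X)=\min_{Q\in\mathcal L_M}(\ell(Q)+\operatorname{dist}(X,Q))$. This function is positive and $1$-Lipschitz, and it is small on $E\cap2B$ when $K$ is large. Take a partition of unity on balls $B'$ of radius $r(X)/100$, where $X$ is the center, such that the doubles have bounded overlap.

Suppose that $B'$ meets $E\cap B$. It lies within $Cr(X)$ of a point where $G^\sharp\le\Lambda$. By (2.5), for every $x\in E\cap2B'$,

$$\operatorname{avg}_{B'}\bigl(|\Theta|+r(X)|\nabla G||h|\bigr)\lesssim W(x).$$

Summing over these balls gives

$$|\beta(\varphi)|\lesssim\int_{E\cap2B}W(x)\sup_{B(x,r(x))}\bigl(|\varphi|+r|\nabla\varphi|\bigr)\,d\sigma(x).\tag{6.7}$$

Fix small constants $\gamma,\tau$, and let $\varphi_Q$ be as in Section 5. Let $\mathcal D$ be the maximal window cubes with $|\beta(\phi\varphi_Q)|\le\gamma\sigma(Q)$. Put

$$F_1=P_*\setminus\bigcup\mathcal D,\qquad\varphi=\phi\Bigl(1-\sum_{Q\in\mathcal D}\varphi_Q\Bigr).$$

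We estimate the supremum in (6.7) for this $\varphi$. It is always $\lesssim1/\tau$, since $r\lesssim\ell(Q)$ on $2B_Q$ for each window cube $Q$.

If $x\in P_*$, then by (6.1) the only function $\varphi_Q$, $Q\in\mathcal D$, that can be nonzero on $B(x,r(x))$ is the one with $x\in Q$, and then $r(x)\le\ell(Q)/K$. So on $P_*$ the supremum is $\lesssim1$. It vanishes there unless $x\in F_1$, or $x\in Q\in\mathcal D$ with $\operatorname{dist}(x,E\setminus Q)<3\tau\ell(Q)$.

By (2.1), (6.6) and Hölder's inequality,

$$1\lesssim\gamma+\tau^{-1}K^{-1/p}+\bigl(\tau^\kappa+\sigma(F_1)\bigr)^{1/p}.$$

Thus $\sigma(F_1)\gtrsim1$ if $\gamma,\tau$ are small and $K$ is large. By (6.5), if $\theta$ is small there is $F_2\subset F_1$ with $\sigma(F_2)\gtrsim1$ on which

$$W\lesssim1,\qquad\mathcal M(\mathbf 1_P\mathbb E_bk)\le\theta^{1/2}.\tag{6.8}$$

### 6.4. Flatness with a transversal normal

**Lemma 6.9.** *There is $c_1\in(0,1)$ with the following property. Given $R_0\ge2$ and $\varepsilon_1>0$, let $\theta$ be small and $K$ large. Then for each window cube $Q$ and each $x\in Q\cap F_2$ there is a unit vector $\omega\in\mathbb R^d$ with $|\omega_i|\ge c_1$ and*

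$$|\omega\cdot(y-x)|\le\varepsilon_1\ell(Q)\qquad\text{for }y\in E\cap B(x,R_0\ell(Q)).$$

*Proof.* Let $R\gg R_0$, to be fixed before $\theta$. For $K$ large, (6.1) has three consequences.

First, $E\cap RB_Q\subset P$.

Second, $h=0$ on $RB_Q$. Indeed, suppose that the support of $H_{Q'}$ meets $RB_Q$, where $Q'\in\mathcal L_j$ and $j<a$. Then $\ell(Q')+\operatorname{dist}(Q',Q)\lesssim R\ell(Q)$. By (6.1), $Q'$ must be an ancestor of $Q$, and so $\ell(Q')\ge K\ell(Q)$. This is impossible.

Third, every $Q'\in\mathcal L_b$ meeting $RB_Q$ has $\ell(Q')\lesssim R\ell(Q)/K$. Otherwise $Q\subset KB_{Q'}$. Since $Q$ contains a cube of $\mathcal L_{b-1}$, that cube is $\widehat{Q'}$, and so $\ell(Q')\le\ell(Q)/K$.

Let $E'$ be the union of $E\cap RB_Q$ and the cubes of $\mathcal L_b$ that meet it. Split $\nu$ into three parts:

* its restriction to the complement of $E'$, which lives outside $RB_Q$;
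* $-\mathbf 1_{E'}(\mathbb E_bk)\sigma$, of mass $\lesssim\theta^{1/2}(R\ell(Q))^n$;
* a sum of measures of mean zero on cubes of $\mathcal L_b$, of total mass $\lesssim(R\ell(Q))^n$.

Here we used (6.8). For any ball $B'$ of radius $t$,

$$\int_{B'}|\Phi(X-y)|\,dX\lesssim t,\qquad\int_{B'}|\Phi(X-y)-\Phi(X-y')|\,dX\lesssim(t|y-y'|)^{1/2}.$$

Let $\xi$ be the value at $x$ of the convolution of $\Phi$ with the first part. Since $\nabla v=\Phi*\nu$,

$$\operatorname{avg}_{R_0B_Q}|\nabla v-\xi|\lesssim R_0/R+R^n\bigl(\theta^{1/2}+(R/K)^{1/2}\bigr).\tag{6.10}$$

Choosing $R$, then $\theta$, then $K$, we make the right side as small as we wish in terms of $R_0$ and $\varepsilon_1$. In particular $|\xi|\lesssim1$.

Because $x\in F_1$ and $h=0$ on $2B_Q$,

$$\Bigl|\int\Theta\cdot\nabla(\phi\varphi_Q)\Bigr|>\gamma\sigma(Q).$$

By (2.5), on $2B_Q$ the function $\nabla G$ has bounded $L^s$ mean for some $s>2$, and $\nabla v-\xi$ has bounded $L^2$ mean. By (6.10) and interpolation, replacing $\nabla v$ by $\xi$ in $\Theta$ changes the integral by less than $\gamma\sigma(Q)/2$.

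After this replacement the last two terms of $\Theta$ contribute nothing, because

$$\int(\partial_iG\,\partial_l\varphi-\partial_lG\,\partial_i\varphi)=0$$

for compactly supported Lipschitz $\varphi$. The first term contributes $\lesssim|\xi e_i|\sigma(Q)$, where $e_i$ is the $i$th coordinate vector. Hence $|\xi e_i|\gtrsim1$, with a constant independent of $R_0$ and $\varepsilon_1$.

Among the real and imaginary parts of the rows of $\xi$, take one whose $i$th entry has the largest modulus, and normalize it to obtain $\omega$. Now apply Lemma 2.6 and (6.10). ∎

### 6.5. Counting the bad cubes

Let $\pi$ be the orthogonal projection onto $e_i^\perp$, and put $c_2=c_1/4$. If $|\omega_i|\ge c_1$, then $|\omega\cdot z|\ge c_1|z|-2|\pi z|$. Therefore

$$|\omega\cdot z|\le c_2|z|\quad\Longrightarrow\quad|\pi z|\ge c_2|z|.\tag{6.11}$$

Apply Lemma 6.9 with $R_0=8C_0\varepsilon^{-2}/c_2$ and $\varepsilon_1=c_2\varepsilon/4$.

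Fix $Q_0\in\mathcal L_a$ and put $F_0=F_2\cap Q_0$. Let $Q\subset Q_0$ be a window cube, $x\in Q\cap F_0$, and $y\in F_0$. If $|x-y|\ge\ell(Q)$, apply Lemma 6.9 to the largest cube between $Q$ and $Q_0$ of length at most $|x-y|$. By (6.11),

$$|\pi(x-y)|\ge c_2|x-y|\qquad\text{whenever }|x-y|\ge\ell(Q).\tag{6.12}$$

Suppose now that $Q$ is also $\varepsilon$-bad. The half-space $\{X:\omega\cdot(X-x)>\varepsilon_1\ell(Q)\}$ has properties 2 and 3 in the definition of a good cube, so property 1 fails. Thus there is a point $Z_Q\in B(x_Q,\varepsilon^{-2}\ell(Q))$ with

$$\omega\cdot(Z_Q-x)=\varepsilon_1\ell(Q),\qquad\delta(Z_Q)>\varepsilon\ell(Q).$$

We claim that $\operatorname{dist}(\pi Z_Q,\pi F_0)\approx\ell(Q)$. The upper bound holds because $x\in F_0$. For the lower bound, let $y\in F_0$. If $|y-x|\ge R_0\ell(Q)$, use (6.12). Otherwise $|\omega\cdot(y-Z_Q)|\le2\varepsilon_1\ell(Q)\le c_2|y-Z_Q|$, and (6.11) applies.

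The balls in $e_i^\perp$ with centers $\pi Z_Q$ and radii $c\ell(Q)$ therefore have bounded overlap. Indeed, if two of them meet, their radii are comparable by the claim, and (6.12) shows that the two cubes are within $C\ell(Q)$ of each other. All these balls lie within $C\ell(Q_0)$ of $\pi x_{Q_0}$. Hence the measures of the $\varepsilon$-bad window cubes in $Q_0$ that meet $F_2$ sum to $\lesssim\sigma(Q_0)$.

Each point of $F_2$ lies in one such cube from each of the layers $\mathcal L_a,\dots,\mathcal L_{b-1}$, and $b-a\ge T$. Summing over $Q_0$ gives

$$T\lesssim T\sigma(F_2)\lesssim1.$$

This is false for large $T$. Lemma 5.4 follows, and with it Theorem 1.1. ∎
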